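\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmI}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\Zp}{\mathbb Z_p}\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\CC}{\mathbb C}\newcommand{\LL}{\mathbb L}\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}
\newcommand{\Fb}{\overline F}\newcommand{\kb}{\overline k}\newcommand{\rbar}{\overline r}
\newcommand{\an}{\mathrm{an}}\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\GL}{GL}
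\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rk}{rk}

\title{Gelfand--Kirillov dimension and mod $p$ cohomology for motivic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime number, $X$ a smooth variety over a number field, and $(X_n)$ the tower of covers trivializing a motivic $p$-adic local system with infinite geometric monodromy. Let $K$ be the Galois group of the tower. We prove that, in every degree, the part of the mod $p$ cohomology of the tower cut out by any fixed Galois representation has Gelfand--Kirillov dimension at most $\dim K-1$. The bound is optimal in this generality and requires no automorphic input. It implies the vanishing of a geometric Iwasawa $\mu$-invariant for all such towers.
\end{abstract}

\maketitle
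\tableofcontents

\section{Introduction}

\subsection{Galois-isotypic cohomology and Gelfand--Kirillov dimension}

Fix a prime number $p$ and a field $k$ that embeds in a finite extension of $\Qp$, for instance a number field. Let $X$ be a smooth geometrically connected variety over $k$ and $\LL$ a $\Zp$-local system of rank $r$ on $X$. We write $K\subseteq\GL_r(\Zp)$ for the image of $\pi_1(X)$, $m$ for its dimension, and $X_n\to X$ for the Galois cover attached to $K_n=K\cap(1+p^nM_r(\Zp))$. For a continuous representation $\rbar$ of $G_k$ on a finite $\Fp$-vector space, we study the admissible smooth representation
\begin{equation}\label{pi}
\pi=\varinjlim_n\Hom_{G_k}\bigl(\rbar,H^i(X_{n,\kb},\Fp)\bigr)
\end{equation}
of $K$. Its Gelfand--Kirillov dimension $\dim_K(\pi)$ is the integer $\delta$ such that $\dim\pi^{K_n}$ grows like $p^{n\delta}$. The trivial bound is $m$. The whole cohomology often attains it, for example when $X$ is a hyperbolic curve and $i=1$.

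For Shimura curves, the representations \eqref{pi} are the candidates for a mod $p$ Langlands correspondence. Their dimension was computed by Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} under genericity assumptions; see \cite{DLH}, \cite{Sor}, \cite{Zha} for later work. These results rely on Hecke algebras and on the Galois representations they carry. In characteristic zero, the Galois action on the completed cohomology of a Shimura variety can also be studied through its Sen operator (\cite{Pan}, \cite{RC}).

A general tower has no Hecke operators. This already happens for a noncongruence cover of a modular curve. Moreover a mod $p$ Galois representation has neither weights nor a Sen operator. We do not know of an earlier bound for \eqref{pi} in this setting. The purpose of this paper is to show that the Galois action always lowers the dimension, as soon as the tower comes from geometry.

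\subsection{The main theorem and some consequences}

We call $\LL$ \emph{motivic} if it is a Tate twist of a tensor product of local systems $R^jf_*\Zp/\text{torsion}$ and of their duals, where the morphisms $f:Y\to X$ are smooth and projective.

\begin{thmI}[Theorem \ref{main}]\label{mainI}
Assume that $\LL$ is motivic and has infinite geometric monodromy. Then, for every $i$ and every $\rbar$,
\[
\dim\Hom_{G_k}\bigl(\rbar,H^i(X_{n,\kb},\Fp)\bigr)=O(p^{n(m-1)})\qquad\text{and}\qquad\dim_K(\pi)\le m-1.
\]
The same holds for cohomology with compact supports, and with coefficients in any constructible $\Fp$-sheaf.
\end{thmI}

There is no condition on $p$, on $\rbar$, or on the reduction of $X$ at $p$. The statement is elementary when the field of constants of the tower is infinite over $k$. Its content lies in the opposite case, where the geometric monodromy group is open in $K$. A basic example is $\LL=\End(T_pE)$ for a non-isotrivial elliptic curve $E$ over $X$. We prove the same bound for the adjoint tower of any Shimura variety of positive dimension, and for its pullback along any morphism (Corollary \ref{shimura}).

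The exponent $m-1$ cannot be lowered in general (Example \ref{sharp}), and the theorem is false for arbitrary local systems (Example \ref{mumford}). On the other hand, the true dimension for Shimura curves is smaller than $m-1$. Thus Theorem \ref{mainI} does not contain the main theorem of \cite{BHHMS}. We have not obtained the sharp bound for noncongruence covers of Shimura curves, and we do not address whether $\pi$ depends only on $\rbar$ at $p$.

In degree one we get a geometric analog of Iwasawa's conjecture on $\mu$-invariants. The groups $H_1(X_{n,\kb},\Zp)_{G_k}$, studied by Katz and Lang \cite{KL}, play the role of class groups.

\begin{thmI}[Corollary \ref{mu}]\label{muI}
Keep the assumptions of Theorem \ref{mainI}. Then $\varprojlim_nH_1(X_{n,\kb},\Zp)_{G_k}$ is a finitely generated torsion Iwasawa module with $\mu$-invariant zero.
\end{thmI}

For a curve, the group $G_k$ is analogous to the monodromy of a fibered $3$-manifold. So Theorem \ref{muI} is an arithmetic counterpart of the sublinear growth of mod $p$ homology expected in \cite{CE11}. We also get a power saving for the number of Tate classes over $k$ (Corollary \ref{tate}).

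All of this comes from a result over a finite extension $F$ of $\Qp$. A local system on a smooth $F$-variety has a Higgs field \cite{LZ}. We say that it has \emph{maximal variation} if this Higgs field is injective on every tangent space. For a motivic local system this means that the period map is an immersion. In the next statement $\LL$ need not be motivic, and the cohomology is that of $X_n$ itself, not of $X_{n,\Fb}$.

\begin{thmI}[Corollary \ref{singer}]\label{singerI}
Let $X$ be smooth over $F$ of dimension $d\ge1$, assume that $\LL$ has maximal variation, and let $\cF$ be an $\Fp$-local system on $X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\varinjlim_nH^i_c(X_n,\cF)=0$ for $i>d+1$.
\item If $X$ is proper, then $\dim H^i(X_n,\cF)=O(p^{n(m-1)})$ for $i\ne d+1$, and
\[
\dim H^{d+1}(X_n,\cF)=(-1)^d\chi(X_{\Fb})\,[F:\Qp]\,\rk(\cF)\,[K:K_n]+O(p^{n(m-1)}).
\]
\end{enumerate}
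\end{thmI}

Over $\Fb$, vanishing above degree $d$ is part of the Calegari--Emerton conjectures for Shimura varieties \cite{CE12}. It is due to Scholze \cite{Sch15}, Hansen--Johansson \cite{HJ} and He \cite{He}. Since $G_F$ has cohomological dimension $2$, it gives vanishing over $F$ above degree $d+2$. The one degree gained in (i) is exactly what bounds the Galois invariants.

\subsection{The proof}

\subsubsection{Residue fields}
Let $x$ be a point of the Berkovich space of $X$, and $\cH(x)_\infty$ the extension of its completed residue field cut out by the tower. If $\LL$ has maximal variation, we show that $\cH(x)_\infty$ has $p$-cohomological dimension at most one (Theorem \ref{pointwise}). Over $\Fb$, a pointwise perfectoidness criterion of this kind is due to He \cite{He}, extending a theorem of Sen \cite{Sen}. We need the statement over $F$, with no roots of unity adjoined, and we give a direct proof.

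We start from a toric tower, which is perfectoid, and remove its $d+1$ directions one at a time. The Higgs field shows that the $d$ Kummer cocycles become coboundaries in a completed algebraic closure. It transforms by the cyclotomic character, so the cyclotomic cocycle becomes a coboundary too. A trace estimate in the spirit of Tate \cite{Tate} shows that deep ramification descends along any $\Zp$-extension with this property.

\subsubsection{Perverse sheaves}
A Berkovich space has topological dimension at most $d$, which gives Theorem \ref{singerI}(i). Duality turns this vanishing into a growth estimate in low degrees, as in \cite{CE12}. We carry this out for all perverse sheaves, following the pattern of generic vanishing theorems such as those of \cite{BSS}. If the monodromy at infinity is infinite, the cohomology of a perverse sheaf is concentrated in one degree up to small errors. The bound on Galois invariants then passes to all constructible complexes.

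\subsubsection{Period maps, and conclusion}
A motivic local system need not have maximal variation. However, by a theorem of Bakker, Brunebarbe and Tsimerman \cite{BBT}, it is pulled back from an algebraic variety $S$ which is finite over a period space. We check that the previous steps apply to $S$, which may be singular, and we push the cohomology of $X$ forward to $S$.

\subsection{Notation}

Throughout, $F$ is a finite extension of $\Qp$, $F_\infty=F(\mu_{p^\infty})$, and $\varepsilon$ is the cyclotomic character. For a field $L$ we write $G_L$ for its absolute Galois group and $\cd_p(L)$ for the $p$-cohomological dimension of $G_L$. Schemes are separated and of finite type over the base field.

A \emph{tower} over a scheme $S$ is a pro-\'etale torsor under a closed subgroup $K\subseteq\GL_r(\Zp)$ of dimension $m\ge1$. It has an associated $\Zp$-local system $\LL$, and we write $S_n$ for its quotient by $K_n$. We do not require the $S_n$ to be connected, so that towers can be pulled back. A sequence $(W_n)$ of finite-dimensional vector spaces is \emph{negligible} if $\dim W_n=O(p^{n(m-1)})$.

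For $S$ over $F$ with a compactification $j:S\hookrightarrow\overline S$ we put $H^i_c(S,\cG)=H^i(\overline S,j_!\cG)$. The symbol $H^i_?$ stands for either $H^i$ or $H^i_c$. We write $S^\an$ for the Berkovich space of $S$. For $x\in S^\an$, we let $\cH(x)$ be the completed residue field and $\cH(x)_\infty$ the fixed field of the kernel of the action of $G_{\cH(x)}$ on the stalk $\LL_x$.

\section{Preliminaries}

We recall two growth estimates and the local description of the Higgs field.

\subsection{Growth in towers}

For $n$ large, $K_n$ is uniform and $K_{n+1}=K_n^p$. In particular $[K:K_n]$ grows like $p^{nm}$.

\begin{lem}\label{growth}
Let $S$ be a scheme over $F$ or $\Fb$ with a tower, and $\cG$ a constructible $\Fp$-sheaf on $S$. Then $\widetilde H^b=\varinjlim_nH^b_?(S_n,\cG)$ is an admissible representation of $K$, and the map $H^b_?(S_n,\cG)\to(\widetilde H^b)^{K_n}$ has negligible kernel and cokernel.
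\end{lem}

\begin{proof}
There is a Hochschild--Serre spectral sequence
\[
E_2^{a,b}=H^a(K_n,\widetilde H^b)\Longrightarrow H^{a+b}_?(S_n,\cG),
\]
and its abutment is finite. If $\widetilde H^{b'}$ is admissible for all $b'<b$, then all the groups $E_2^{a,b'}$ are finite, hence so is $E_2^{0,b}$. Admissibility follows by induction.

It remains to see that $H^a(K_n,\tau)$ is negligible for $a\ge1$ and $\tau$ admissible. Let $H\subseteq K$ be a uniform open subgroup. By a theorem of Harris (see \cite[Thm.~2.1]{BLLS}),
\[
\dim\tau^{K_n}=\rk_{\Fp[[H]]}(\tau^\vee)\,[H:K_n]+O(p^{n(m-1)}).
\]
Choose an exact sequence $0\to\tau\to C(H,\Fp)^s\to\tau'\to0$. The middle term has no higher cohomology and ranks are additive, so $H^1(K_n,\tau)$ is negligible. The case $a>1$ follows by dimension shifting.
\end{proof}

\subsection{Local Galois cohomology}

Let $W$ be a finite-dimensional representation of $G_F$ over $\Fp$ or $\Qp$, and put $h^a=\dim H^a(F,W)$. By Tate's duality and Euler characteristic formula \cite[II.5]{Ser}, $h^a=0$ for $a>2$ and
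\begin{equation}\label{euler}
h^0,h^2\le\dim W,\qquad h^1=h^0+h^2+[F:\Qp]\dim W.
\end{equation}
In particular a negligible sequence of representations has negligible cohomology. The long exact sequence gives the following.

\begin{lem}\label{stable}
Let $W_n\to W'_n$ be maps of representations of $G_F$ with negligible kernel and cokernel. Then $W_n^{G_F}$ is negligible if and only if $(W'_n)^{G_F}$ is.
\end{lem}

We will also use that, if $L'/L$ is a finite extension of fields containing $\Qp$, then
\begin{equation}\label{cdfinite}
\cd_p(L')=\cd_p(L).
\end{equation}
Indeed $G_L$ is torsion free because $L$ is not formally real, so \cite{Ser65} applies.

\subsection{The Higgs field}\label{higgs}

Let $\LL$ be a $\Zp$-local system on a smooth rigid space $X$ of dimension $d$ over $F$. Liu and Zhu \cite[Thm.~2.1]{LZ} attach to $\LL[1/p]$ a vector bundle $\mathcal M$ on $X_{\widehat F_\infty}$ with a nilpotent Higgs field $\vartheta:\mathcal M\to\mathcal M\otimes\Omega^1(-1)$. The construction commutes with pullback.

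\begin{defn}
The local system $\LL$ has \emph{maximal variation} if the map $T_X(1)\to\End(\mathcal M)$ given by $\vartheta$ is injective on every fiber.
\end{defn}

Here is the local description \cite[Prop.~2.8 and \S2.3]{LZ}. The space $X$ is covered by affinoids $Y=\mathrm{Spa}(B)$ having a toric chart $T_1,\dots,T_d$. Adjoining $\mu_{p^\infty}$ and all $T_i^{1/p^n}$ and completing gives an affinoid perfectoid $Y_\infty=\mathrm{Spa}(B_\infty)$. It has an action of $\Gamma=\Zp(1)^d\rtimes\Gal(F_\infty/F)$. Fix a basis of $\Zp(1)$ and let $\gamma_1,\dots,\gamma_d$ be the resulting basis of $\Zp(1)^d$. Then $M=\mathcal M(Y)$ is identified with a $\Gamma$-stable finite projective $B\widehat\otimes_F\widehat F_\infty$-submodule of $(\LL\otimes\widehat\cO)(Y_\infty)$ such that
\begin{equation}\label{decompletion}
M\otimes_{B\widehat\otimes\widehat F_\infty}B_\infty=(\LL\otimes\widehat\cO)(Y_\infty).
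\end{equation}
The $\gamma_i$ act unipotently on $M$, and $\vartheta=\sum_i\log(\gamma_i)\otimes dT_i/T_i$ up to sign. So maximal variation means that the $\log(\gamma_i)$ are linearly independent in every fiber.

Assume that $X$ is geometrically connected and that $\LL$ is de Rham at one classical point. Then $\LL$ is de Rham, and $D_\dR(\LL)$ is a vector bundle with an integrable connection $\nabla$ and a filtration by subbundles, whose formation commutes with pullback \cite[Thm.~1.5, Thm.~3.9]{LZ}. In this case $(\mathcal M,\vartheta)$ is, up to Tate twists, the base change of $(\gr D_\dR(\LL),\gr\nabla)$ \cite[\S3.2]{LZ}. Maximal variation can then be checked on $\gr\nabla$ at classical points.

\section{Residue fields at infinite level}

We prove that maximal variation forces $\cd_p(\cH(x)_\infty)\le1$ at every point $x$.

\subsection{Descent of deep ramification}

Let $L$ be an algebraic extension of a complete nonarchimedean field extension of $\Qp$, and let $C$ be the completion of $\overline L$. We call $L$ \emph{deeply ramified} if its completion is perfectoid. By \cite[\S6.6]{GR} (see also \cite[Rk.~3.3]{Sch12}) this is equivalent to $\Omega_{\cO_{\overline L}/\cO_L}=0$. In particular the property passes to algebraic extensions. If $L$ is deeply ramified, then $G_L$ is the absolute Galois group of a field of characteristic $p$ \cite[Thm.~3.7]{Sch12}, so $\cd_p(L)\le1$.

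\begin{prop}\label{descent}
Let $\kappa:G_L\to\Zp$ be a continuous homomorphism and $L_\kappa$ the fixed field of its kernel. Assume that there is $\beta\in C$ with $\sigma(\beta)-\beta=\kappa(\sigma)$ for all $\sigma\in G_L$. If $L_\kappa$ is deeply ramified, then so is $L$.
\end{prop}

\begin{proof}
We may assume that $L$ is complete and $\kappa\ne0$. After dividing $\kappa$ and $\beta$ by a power of $p$, we may assume that $\kappa(\gamma)=1$ for some $\gamma\in G_L$. Let $L_n\subseteq L_\kappa$ be the subextension of degree $p^n$, with ring of integers $\cO_n$, and write $\Tr=\Tr_{L_n/L}$.

\emph{Step 1: $p^2\in\Tr(\cO_n)$.} We have $|\sigma(\beta)-\beta|\le|p|^n$ for $\sigma\in G_{L_n}$. Ax's lemma \cite{Ax} says that an element of $\overline L$ whose conjugates over $L_n$ lie within distance $\delta$ of it lies within distance $\delta|p|^{-p/(p-1)^2}$ of $L_n$. Applying it to a close algebraic approximation of $\beta$, we find $b\in L_n$ with $|\beta-b|\le|p|^{n-2}$. Since $\gamma(\beta)-\beta=1$, the element
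\[
y=p^{2-n}\bigl(1-(\gamma(b)-b)\bigr)
\]
lies in $\cO_n$. Its trace is $p^{2-n}\cdot p^n=p^2$.

\emph{Step 2: $p^5$ kills $\Omega_{\cO_n/\cO_L}$.} Since $L$ is complete, the normed space $L_n$ has a basis $(e_j)$ such that $|\sum a_je_j|\ge|p|\max_j|a_je_j|$ for all $a_j\in L$. We scale it so that $|p|<|e_j|\le1$. Let $(e_j^*)$ be the dual basis for the trace form. The coordinates of $z\in\cO_n$ are the $\Tr(e_j^*z)$, so
\[
\Tr(p^2e_j^*\cO_n)\subseteq\cO_L.
\]
As $\Tr(p^{-3}y)\notin\cO_L$, the fractional ideal $p^2e_j^*\cO_n$ does not contain $p^{-3}$. Hence $p^5e_j^*\in\cO_n$.

The element $e=\sum_je_j\otimes e_j^*$ is the diagonal idempotent of $L_n\otimes_LL_n$. The ring $\cO_n\otimes_{\cO_L}\cO_n$ is torsion free, so it is a subring, and it contains $p^5e$. Let $I$ be the kernel of the multiplication map $\cO_n\otimes_{\cO_L}\cO_n\to\cO_n$. Then $p^5e$ kills $I$ and maps to $p^5$. So $p^5$ kills $I/I^2=\Omega_{\cO_n/\cO_L}$.

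\emph{Step 3.} Passing to the limit, $p^5$ kills $\Omega=\Omega_{\cO_{L_\kappa}/\cO_L}$. Since $L_\kappa$ is deeply ramified, every element of $\cO_{L_\kappa}$ has the form $a^p+pa'$ with $a,a'\in\cO_{L_\kappa}$. Thus $\Omega=p\Omega$, and so $\Omega=0$. The exact sequence
\[
\cO_{\overline L}\otimes_{\cO_{L_\kappa}}\Omega\longrightarrow\Omega_{\cO_{\overline L}/\cO_L}\longrightarrow\Omega_{\cO_{\overline L}/\cO_{L_\kappa}}=0
\]
finishes the proof.
\end{proof}

\subsection{Towers of maximal variation}

\begin{thm}\label{pointwise}
Let $X$ be a smooth $F$-scheme of pure dimension $d\ge1$ with a tower such that $\LL$ has maximal variation. Then $\cd_p(\cH(x)_\infty)\le1$ for every $x\in X^\an$.
\end{thm}

\begin{proof}
Choose a toric affinoid $Y$ containing $x$ and keep the notation of \S\ref{higgs}. Put $L=\cH(x)_\infty$ and let $C$ be the completion of $\overline L$. A choice of $p$-power roots of $1$ and of the $T_i$ in $\overline L$ gives a map $B_\infty\to C$, equivariant for a homomorphism $G_L\to\Gamma$. By \eqref{decompletion} we get a $G_L$-equivariant identification
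\[
M\otimes_{B\widehat\otimes\widehat F_\infty}C=\LL_x\otimes_{\Zp}C=C^r,
\]
where the second equality uses a basis of $\LL_x$. As $G_L$ acts trivially on $\LL_x$, it acts on $C^r$ coordinate by coordinate.

Let $N_i\in M_r(C)$ be the matrix of $\log(\gamma_i)\otimes1$. The $N_i$ are nilpotent and commute. They are linearly independent over $C$ by assumption. In $\Gamma$ we have $\sigma\gamma_i\sigma^{-1}=\gamma_i^{\varepsilon(\sigma)}$, hence
\begin{equation}\label{twist}
\sigma(N_i)=\varepsilon(\sigma)N_i\qquad(\sigma\in G_L).
\end{equation}

\emph{Step 1: the Kummer directions.} Put $L_0=L(\mu_{p^\infty})$ and $L_i=L_{i-1}(T_i^{1/p^\infty})$ for $1\le i\le d$. The image of $\sigma\in G_{L_0}$ in $\Gamma$ is $\prod_i\gamma_i^{\kappa_i(\sigma)}$, where $\kappa_i:G_{L_0}\to\Zp$ is the Kummer character of $T_i$. Choose $r$ elements of $M$ whose images form a basis of $C^r$, and let $P\in\GL_r(C)$ have these images as columns. Then
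\begin{equation}\label{cocycle}
\sigma(P)=\exp\Bigl(\sum_i\kappa_i(\sigma)N_i\Bigr)P\qquad(\sigma\in G_{L_0}).
\end{equation}
Let $C_0=C^{G_{L_0}}$. By \eqref{twist} the $N_i$ have entries in $C_0$. Since they are linearly independent, the map $(a_i)\mapsto\exp(\sum a_iN_i)$ identifies $\mathbb G_a^d$ with a closed subgroup $U$ of $\GL_r$ over $C_0$.

By \eqref{cocycle} the closed subvariety $U_CP$ of $\GL_{r,C}$ is stable under $G_{L_0}$. For any $C_0$-vector space $W$, a $G_{L_0}$-stable $C$-subspace of $W\otimes_{C_0}C$ is defined over $C_0$, as one sees from reduced echelon forms. Applying this to the ideal of $U_CP$, we see that $U_CP$ descends to a $U$-torsor over $C_0$. This torsor has a point $Q\in\GL_r(C_0)$, because $H^1(C_0,\mathbb G_a)=0$. Write $P=\exp(\sum\beta_iN_i)Q$ with $\beta_i\in C$. Then \eqref{cocycle} becomes
\[
\sigma(\beta_i)-\beta_i=\kappa_i(\sigma)\qquad(\sigma\in G_{L_0}).
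\]

The completion of $\cH(x)(\mu_{p^\infty},T_1^{1/p^\infty},\dots,T_d^{1/p^\infty})$ is a completed residue field of $Y_\infty$, so it is perfectoid \cite[Cor.~6.7]{Sch12}. Hence $L_d$ is deeply ramified. Applying Proposition \ref{descent} to $\kappa_i|_{G_{L_{i-1}}}$ for $i=d,\dots,1$, we find that $L_0$ is deeply ramified.

\emph{Step 2: the cyclotomic direction.} Let $u\in C^\times$ be a nonzero entry of $N_1$. Choose $u_0\in\overline L^\times$ with $|u/u_0-1|<1$ and put $L'=L(\mu_{2p},u_0)$. By \eqref{twist}, the element $\beta=\log(u/u_0)$ satisfies
\[
\sigma(\beta)-\beta=\log\varepsilon(\sigma)\qquad(\sigma\in G_{L'}).
\]
The kernel of $\log\varepsilon$ on $G_{L'}$ has fixed field $L'(\mu_{p^\infty})$. This field contains $L_0$, so it is deeply ramified. By Proposition \ref{descent}, so is $L'$. We conclude by \eqref{cdfinite}.
\end{proof}

\section{Cohomology over a $p$-adic field}

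In this section $S$ is an $F$-scheme with a tower. We do not assume that $S$ is smooth. We bound Galois invariants under the following two conditions.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} We have $\cd_p(\cH(x)_\infty)\le1$ for all $x\in S^\an$.
\item\label{B} Let $Z$ be a smooth curve over $\Fb$, $z\in Z$ a closed point, and $g:Z\setminus\{z\}\to S_{\Fb}$ a morphism that does not extend to $z$. Then $g^*\LL$ has infinite monodromy around $z$.
\end{enumerate}

\subsection{Vanishing at infinite level}

\begin{prop}\label{vanishing}
Assume \ref{A}. Let $\cG$ be a constructible $\Fp$-sheaf on $S$ whose support has dimension at most $e$. For $i>e+1$ we have $\varinjlim_nH^i_c(S_n,\cG)=0$, and $H^i_c(S_n,\cG)$ is negligible.
\end{prop}

\begin{proof}
We replace $S$ by the closure of the support, and choose a compactification $j:S\hookrightarrow\overline S$ of dimension at most $e$. The tower defines a sheaf $C(K,\Fp)=\varinjlim\Fp[K/K_n]$ on $S$. Put $\cG_\infty=j_!(\cG\otimes C(K,\Fp))$. The limit in the statement is $H^i(\overline S,\cG_\infty)$. By \cite[Thm.~7.1.1]{Ber} it is also the \'etale cohomology of $\overline S^\an$ with coefficients in $\cG_\infty$.

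Let $\nu$ be the projection from the \'etale site of $\overline S^\an$ to its underlying topological space. By \cite[Prop.~4.2.4]{Ber},
\[
(R^q\nu_*\cG_\infty)_x=H^q(\cH(x),\cG_{\infty,x}).
\]
This is zero for $x\notin S^\an$. For $x\in S^\an$, let $K_x\subseteq K$ be the image of $G_{\cH(x)}$. As a representation of $K_x$, the space $C(K,\Fp)$ is a direct sum of copies of $C(K_x,\Fp)$. By Shapiro's lemma, the stalk is a direct sum of copies of $H^q(\cH(x)_\infty,\cG_x)$. So $R^q\nu_*\cG_\infty=0$ for $q>1$ by \ref{A}.

The space underlying $\overline S^\an$ is compact of topological dimension at most $e$ \cite[Prop.~1.2.18]{Ber}, so sheaves on it have no cohomology above degree $e$. The Leray spectral sequence gives the first assertion. The second follows from Lemma \ref{growth}.
\end{proof}

\subsection{The contribution of infinity}

\begin{prop}\label{infinity}
Assume \ref{B}. For every $\cG\in D^b_c(S_{\Fb},\Fp)$, the cone of
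\[
R\Gamma_c(S_{n,\Fb},\cG)\longrightarrow R\Gamma(S_{n,\Fb},\cG)
\]
has negligible cohomology.
\end{prop}

\begin{proof}
We identify $\Fb$ with $\CC$ and use the complex topology. The complexes satisfying the conclusion form a triangulated subcategory. By induction on the dimension of the support, it suffices to treat $\cG=Rj_*\cF$, where $j:U\hookrightarrow S$ is a smooth irreducible locally closed subvariety and $\cF$ is a local system on $U$.

Choose a compactification $\overline S$ of $S$. By resolution of singularities, there is a smooth compactification $\bar\jmath:U\hookrightarrow\overline U$ with normal crossings boundary such that $j$ extends to $\overline U\to\overline S$ and the preimage $D$ of $\overline S\setminus S$ is a union of boundary components. Since $\overline U\setminus D$ is proper over $S$, the cone in question is
\[
R\Gamma\bigl(D,\,R\bar\jmath_*(\cF\otimes\Fp[K/K_n])|_D\bigr).
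\]
These complexes on $D$ are constructible for a single finite triangulation, independent of $n$. So it is enough to show that their stalks have negligible cohomology.

The cohomology of a stalk is $H^*(\mathbb Z^b,\cF\otimes\Fp[K/K_n])$, where $\mathbb Z^b$ is a local fundamental group. One of its basis elements, say $t$, is a loop around a component of $D$. Applying \ref{B} to a curve transverse to that component, we see that the image of $t$ in $K$ has infinite order. Its order in $K/K_n$ therefore grows like $p^n$, and $t$ has $O(p^{n(m-1)})$ orbits on $K/K_n$. The kernel and cokernel of $t-1$ on $\cF\otimes\Fp[K/K_n]$ have dimension at most $\rk(\cF)$ times the number of orbits. So they are negligible, and hence so is the cohomology of $\mathbb Z^b$.
\end{proof}

\subsection{Perverse sheaves}

We use the middle perverse t-structure \cite{BBD}, normalized so that $\cF[d]$ is perverse when $\cF$ is a local system on a smooth scheme of dimension $d$. We let $E$ be $\Fp$ or $\Qp$. Sheaves over $\Qp$ are assumed to have a $\Zp$-model.

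\begin{prop}\label{perverse}
Assume \ref{A} and \ref{B}, and let $\cP$ be a perverse $E$-sheaf on $S$. The following sequences are negligible:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^i_?(S_n,\cP)$ for $i\ne1$;
\item $H^i_?(S_{n,\Fb},\cP)$ for $i\ne0$;
\item $H^0_?(S_{n,\Fb},\cP)^{G_F}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Assume first that $E=\Fp$. The cohomology sheaf of $\cP$ in degree $b$ has support of dimension at most $-b$. By Proposition \ref{vanishing}, $H^i_c(S_n,\cP)$ is negligible for $i\ge2$. Verdier duality over $\Fb$ and Tate duality for $G_F$ give
\[
H^i(S_n,\cP)^\vee\cong H^{2-i}_c(S_n,\mathbb D\cP(1)).
\]
Since $\mathbb D\cP(1)$ is perverse, $H^i(S_n,\cP)$ is negligible for $i\le0$. By Proposition \ref{infinity} and \eqref{euler}, the maps $H^i_c(S_n,\cP)\to H^i(S_n,\cP)$ have negligible kernel and cokernel. This proves (i) for $\Fp$.

For $E=\Qp$, choose a perverse $\Zp$-model of $\cP$ and divide it by its torsion. Its reduction $\overline\cP$ mod $p$ is then perverse. We have $\dim H^i_?(S_n,\cP)\le\dim H^i_?(S_n,\overline\cP)$ by universal coefficients.

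(ii) Consider the spectral sequence
\[
E_2^{a,b}=H^a\bigl(F,H^b_?(S_{n,\Fb},\cP)\bigr)\Longrightarrow H^{a+b}_?(S_n,\cP).
\]
It lives in the columns $a=0,1,2$, so $E_2^{1,b}=E_\infty^{1,b}$. By \eqref{euler},
\[
\dim H^b_?(S_{n,\Fb},\cP)\le\dim E_2^{1,b}\le\dim H^{b+1}_?(S_n,\cP),
\]
and we apply (i).

(iii) The same spectral sequence gives
\[
\dim E_2^{0,0}\le\dim H^0_?(S_n,\cP)+\dim E_2^{2,-1}.
\]
The first term is $O(p^{n(m-1)})$ by (i). So is the second, by (ii) and \eqref{euler}.
\end{proof}

\begin{cor}\label{singer}
Theorem \ref{singerI} holds.
\end{cor}

\begin{proof}
By Theorem \ref{pointwise}, $S=X$ satisfies \ref{A}. So (i) is Proposition \ref{vanishing}. If $X$ is proper then \ref{B} is empty, and Proposition \ref{perverse}(i) applies to $\cF[d]$. Finally, \eqref{euler} gives
\[
\sum_i(-1)^i\dim H^i(X_n,\cF)=-[F:\Qp]\,\chi(X_{n,\Fb},\cF)=-[F:\Qp]\,[K:K_n]\,\rk(\cF)\,\chi(X_{\Fb}),
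\]
which determines the remaining degree.
\end{proof}

\subsection{Galois invariants in all degrees}

\begin{thm}\label{criterion}
Assume that $S$ satisfies \ref{A} and \ref{B}. Let $h:X\to S$ be any morphism of $F$-schemes, and give $X$ the pulled back tower. Let $\cF$ be a constructible $E$-sheaf on $X$ and $V$ a finite-dimensional representation of $G_F$ over $E$. Then for every $i$ the sequence
\[
\Hom_{G_F}\bigl(V,H^i_?(X_{n,\Fb},\cF)\bigr)
\]
is negligible. If $E=\Fp$, its inductive limit is an admissible representation of $K$ of Gelfand--Kirillov dimension at most $m-1$.
\end{thm}

\begin{proof}
Replacing $\cF$ by $\cF\otimes V^\vee$, we may assume that $V$ is the trivial character. Let $\cG$ be $Rh_*\cF$ or $Rh_!\cF$, according to the supports. This is a bounded constructible complex on $S$. There is a $G_F$-equivariant spectral sequence
\[
E_2^{a,b}=H^a_?\bigl(S_{n,\Fb},{}^p\!\cH^b(\cG)\bigr)\Longrightarrow H^{a+b}_?(X_{n,\Fb},\cF),
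\]
supported in a bounded region independent of $n$. By Proposition \ref{perverse}(ii), the terms with $a\ne0$ are negligible. So $H^i_?(X_{n,\Fb},\cF)$ and $E_2^{0,i}$ are both linked to $E_\infty^{0,i}$ by equivariant maps with negligible kernel and cokernel. The first assertion follows from Proposition \ref{perverse}(iii) and Lemma \ref{stable}.

Let $E=\Fp$ and $\widetilde H^i=\varinjlim H^i_?(X_{n,\Fb},\cF)$. The limit in the statement is $\pi=(\widetilde H^i)^{G_F}$, which is admissible by Lemma \ref{growth}. By Lemmas \ref{growth} and \ref{stable}, the sequence $\pi^{K_n}=((\widetilde H^i)^{K_n})^{G_F}$ is negligible.
\end{proof}

\section{Global applications}

We show that every motivic tower is, after a finite cover, pulled back from a scheme satisfying \ref{A} and \ref{B}. We then deduce the main results.

\subsection{Period images}\label{period}

Fix an isomorphism $\Fb\cong\CC$. Let $X$ be smooth and geometrically connected over $F$, with a tower such that $\LL$ is motivic and has infinite geometric monodromy. In this subsection we assume that $K\subseteq1+p^2M_r(\Zp)$.

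Over $\CC$ we have $\LL=\VV\otimes\Zp$ for a polarized integral variation of Hodge structure $\VV$. Its monodromy lies in the principal congruence subgroup $\Delta$ of level $p^2$ of the automorphism group of the polarized lattice. The group $\Delta$ is torsion free. Let $\varphi:X(\CC)\to\Delta\backslash\mathcal D$ be the period map. By \cite[Thm.~1.1]{BBT}, $\varphi$ is the composite of a dominant algebraic morphism $X_\CC\to S_0$, with $S_0$ quasi-projective, and a closed analytic immersion $S_0(\CC)\hookrightarrow\Delta\backslash\mathcal D$.

Let $S$ be the normalization of $S_0$ in the algebraic closure of $\CC(S_0)$ inside $\CC(X)$. We get a dominant morphism $h:X_\CC\to S$ with geometrically integral generic fiber, and a finite map
\[
\psi:S(\CC)\longrightarrow\Delta\backslash\mathcal D.
\]
By Nagata's theorem and resolution of singularities, $X_\CC$ is a dense open subvariety of a smooth variety $X'$ to which $h$ extends as a proper surjection $h':X'\to S$. The map $\psi\circ h'$ is horizontal on $X$, hence on $X'$. So it defines a variation $\VV'$ on $X'$ extending $\VV$.

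The filtered flat bundle $\cE'$ of $\VV'$ is algebraic, with regular singularities (\cite[II.5.9]{Del}, \cite[Thm.~4.13]{Sch73}). On $X$ it is the Gauss--Manin connection $\cE$ with its Hodge filtration. Replacing $F$ by a finite extension, we may assume that $S$, $X'$, $h'$, $\cE'$ and the isomorphism $\cE'|_X\cong\cE$ are defined over $F$.

\begin{lem}\label{descends}
The tower on $X$ is the pullback by $h$ of a tower on $S$.
\end{lem}

\begin{proof}
The variety $S$ is normal and the generic fiber of $h$ is geometrically integral. Hence $\pi_1(X_{\Fb})\to\pi_1(S_{\Fb})$ is surjective. It follows that $\pi_1(X)\to\pi_1(S)$ is surjective, with the same kernel. This kernel acts trivially on $\LL$, because the local system $\VV$ is pulled back from $S(\CC)$.
\end{proof}

We write $\LL'$ for the resulting local system on $X'$.

\begin{lem}\label{KS}
The local system $\LL'$ is de Rham and has a nonzero Hodge--Tate weight at every closed point. If $Z\subseteq X'$ is a smooth locally closed subscheme on which $\psi\circ h'$ is an immersion, then $\LL'|_Z$ has maximal variation.
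\end{lem}

\begin{proof}
By the relative comparison theorem \cite[Thm.~8.8]{Sch13}, $\LL$ is de Rham and $D_\dR(\LL)$ is the analytification of $\cE$. So $\LL'$ is de Rham (\S\ref{higgs}), and $D_\dR(\LL')$ and $\cE'$ are isomorphic as filtered flat bundles on the rigid space of $X$.

Let $z$ be a closed point of $X'$. Both connections are trivial on a small polydisc around $z$. On the part of this polydisc lying in $X$, the isomorphism is given by a matrix of functions with zero differential. This part is the complement of a proper Zariski closed subset, so it is connected and the matrix is constant. Hence the isomorphism extends to the polydisc. It respects the filtrations, because these consist of subbundles that agree on a Zariski dense open subset.

The Hodge--Tate weights at $z$ are therefore given by the Hodge numbers of $\VV$. They are not all equal. Otherwise the polarization would be definite and the monodromy of $\VV$ finite. Moreover $\gr\nabla$ on $D_\dR(\LL')$ is identified at $z$ with the differential of $\psi\circ h'$. This gives the last assertion.
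\end{proof}

\begin{prop}\label{AB}
The tower on $S$ satisfies \ref{A} and \ref{B}.
\end{prop}

\begin{proof}
Let $x\in S^\an$ lie over the point $\eta$ of the scheme $S$. Choose a closed point $\eta'$ of the fiber of $h'$ over $\eta$. Extending the absolute value to the residue field of $\eta'$ gives a point $x'\in X'^{\,\an}$ with $\cH(x')$ finite over $\cH(x)$. By \eqref{cdfinite} it suffices to treat $x'$.

Suppose that $\eta'$ is a closed point of $X'$. Then $\cH(x')$ is finite over $\Qp$. Its Galois group has infinite image in $K$ by Lemma \ref{KS}, since a representation with finite image has all its Hodge--Tate weights equal to zero. So $p^\infty$ divides $[\cH(x')_\infty:\Qp]$, and $\cd_p(\cH(x')_\infty)\le1$ by \cite[II.3.3]{Ser}.

Otherwise the closure of $\eta'$ has positive dimension and is generically finite over its image in $S$. As $\psi$ is finite, $\psi\circ h'$ is an immersion on a smooth dense open subscheme $Z$ of this closure. We have $x'\in Z^\an$. Lemma \ref{KS} and Theorem \ref{pointwise} give $\cd_p(\cH(x')_\infty)\le1$. This proves \ref{A}.

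Let $g:Z\setminus\{z\}\to S_\CC$ be a morphism from a punctured curve, with finite monodromy around $z$. The monodromy in $\Delta$ is then trivial. The map $\psi\circ g$ is horizontal, since $g$ lifts to $X'$ after a finite cover. By Griffiths' theorem on removable singularities \cite[Thm.~9.5]{Gri}, $\psi\circ g$ extends holomorphically to $z$. As $\psi$ is proper, $g$ maps a punctured neighborhood of $z$ into a compact subset of $S(\CC)$. So $g$ extends to $z$. This proves \ref{B}.
\end{proof}

\subsection{Gelfand--Kirillov dimensions}

We return to the setting of the introduction. Thus $k$ embeds in a finite extension of $\Qp$, and $X$ is smooth and geometrically connected over $k$.

\begin{thm}\label{main}
Assume that $\LL$ is motivic and has infinite geometric monodromy. Let $\cF$ be a constructible $E$-sheaf on $X$ and $V$ a finite-dimensional representation of $G_k$ over $E$. Then for every $i$,
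\[
\dim\Hom_{G_k}\bigl(V,H^i_?(X_{n,\kb},\cF)\bigr)=O(p^{n(m-1)}).
\]
If $E=\Fp$, the inductive limit of these spaces has Gelfand--Kirillov dimension at most $m-1$.
\end{thm}

\begin{proof}
Choose embeddings $k\hookrightarrow F$ and $\kb\hookrightarrow\Fb$. Passing from $\kb$ to $\Fb$ does not change the cohomology, and passing from $G_k$ to $G_F$ can only enlarge the space of equivariant maps. So we may work over $F$, keeping the same $K$-torsor, and we may enlarge $F$.

In particular we may assume that the connected components of $X_2$ are geometrically connected. It suffices to treat each of them with its $K_2$-torsor. We are then in the situation of \S\ref{period}. The result follows from Lemma \ref{descends}, Proposition \ref{AB} and Theorem \ref{criterion}.
\end{proof}

\begin{cor}\label{mu}
Keep the assumptions of Theorem \ref{main}, and let $H\subseteq K$ be a uniform open subgroup. Then $\mathcal X=\varprojlim_nH_1(X_{n,\kb},\Zp)_{G_k}$ is a finitely generated torsion $\Zp[[H]]$-module with $\mu$-invariant zero. If $X$ is a curve and $J_n$ is the Jacobian of the smooth compactification of $X_n$, then $\dim J_n(k)[p]=O(p^{n(m-1)})$.
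\end{cor}

\begin{proof}
The Pontryagin dual of $\mathcal X/p$ is $\varinjlim_nH^1(X_{n,\kb},\Fp)^{G_k}$. By Theorem \ref{main}, $\mathcal X/p$ is finitely generated and torsion over $\Fp[[H]]$. So $\mathcal X$ is finitely generated. A finite free resolution of $\mathcal X$ gives
\[
\rk_{\Fp[[H]]}(\mathcal X/p)=\rk_{\Zp[[H]]}(\mathcal X)+\rk_{\Fp[[H]]}(\mathcal X[p]).
\]
Both terms on the right therefore vanish, which is the first assertion. For the second, $J_n(k)[p]$ embeds in $H^1(X_{n,\kb},\mu_p)^{G_k}$.
\end{proof}

Taking $E=\Qp$ in Theorem \ref{main} we get:

\begin{cor}\label{tate}
Keep the assumptions of Theorem \ref{main}. For every $j$, the space $H^{2j}(X_{n,\kb},\Qp(j))^{G_k}$ has dimension $O(p^{n(m-1)})$. In particular this holds for the span of the classes of algebraic cycles defined over $k$.
\end{cor}

The next statement covers Shimura varieties that are not known to carry a family of motives, as well as noncongruence covers.

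\begin{cor}\label{shimura}
Let $S$ be a Shimura variety of positive dimension and neat level $K^pK_p$ for a group $G$, over a number field $k$. Let $K$ be the image of $K_p$ in $G^{\mathrm{ad}}(\Qp)$, acting on a stable lattice in the adjoint representation. Then the conclusions of Theorem \ref{main} hold for the pullback of the $K$-tower of $S$ along any morphism of $k$-schemes $X\to S$.
\end{cor}

\begin{proof}
We check \ref{A} and \ref{B} for $S_F$ and apply Theorem \ref{criterion}. By \cite[Thm.~1.2]{DLLZ}, the adjoint local system is de Rham and its filtered connection is the automorphic one. Thus $\gr\nabla$ is given by the adjoint action of $\mathfrak g^{-1,1}$ on the Lie algebra $\mathfrak g$ of $G^{\mathrm{ad}}$. This action is faithful, so Theorem \ref{pointwise} gives \ref{A}.

The fundamental group of a component of $S(\CC)$ is torsion free and embeds in $K$. So a punctured disc with finite monodromy lifts to the bounded symmetric domain, and the lift extends across the puncture. This gives \ref{B}.
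\end{proof}

\subsection{Limits of the theorem}

We end with two examples.

\begin{ex}\label{sharp}
The exponent $m-1$ is optimal. Let $Y$ be an open modular curve with a universal elliptic curve $A$, and $x\in Y(k)$ a point whose complex multiplication is defined over the number field $k$. Take $X=Y\setminus\{x\}$ and $\LL=\End(T_pA)$. Then $K$ is open in $\mathrm{PGL}_2(\Zp)$, so $m=3$. The functions on the geometric fiber of $Y_n$ over $x$ inject into $H^1_c(X_{n,\kb},\Fp)$. The group $G_k$ acts on this fiber through a one-dimensional torus in $K$, so the number of its orbits is at least a positive multiple of $p^{2n}$. The same lower bound then holds for $\dim H^1_c(X_{n,\kb},\Fp)^{G_k}$.
\end{ex}

\begin{ex}\label{mumford}
Some hypothesis on $\LL$ is needed. Let $X$ be a split Mumford curve of genus $g\ge2$ over $F$. The topological fundamental group of $X^\an$ is free of rank $g$. Embed it in $\GL_2(\Zp)$, with closure $K$. This defines a tower of Mumford curves with infinite geometric monodromy. The first cohomology group of the skeleton of $X_n$ injects into $H^1(X_{n,\Fb},\Fp)^{G_F}$. It has dimension $(g-1)[K:K_n]+1$, which grows like $p^{nm}$.
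\end{ex}

\end{document}
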